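# Explicit Tree Codes at the Singleton Bound, List Decodable up to Capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every rate $R$ and every $\varepsilon>0$ we construct an infinite linear tree code over a constant-size alphabet with rate at least $R$ and distance at least $1-R-\varepsilon$. In deterministic polynomial time it can be encoded, uniquely decoded up to half this distance, and list decoded up to suffix distance $1-R-\varepsilon$. All three bounds are optimal up to $\varepsilon$. We deduce a uniform, deterministic, polynomial-time interactive coding scheme of constant rate that tolerates the optimal fraction $1/4-\varepsilon$ of adversarial errors. We also obtain such a scheme with rate arbitrarily close to 1 against a constant fraction of errors.

## 1. Introduction

Write $(s,T]$ for $\{s+1,\dots,T\}$. An *$(a,b)$-code* is a map $C$ from sequences over $\mathbb F_2^a$ to sequences over $\mathbb F_2^b$ such that $C(x)_t$ depends only on $x_{\le t}$. Its *rate* is $a/b$. Its *depth*, which may be infinite, is the length of the sequences.

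The code is a *tree code of distance $\delta$* if, whenever $x$ and $x'$ first differ at position $u+1$, their encodings differ in at least $\delta(T-u)$ positions of $(u,T]$ for every $T>u$. The *suffix distance* [FGOS, BE] of two words of length $T$ is the maximum, over $0\le u<T$, of the fraction of positions in $(u,T]$ where they differ.

### 1.1 Previous work

Schulman [Sch] proved that tree codes with constant rate, distance and alphabet size exist, and used them to protect interactive protocols from noise. Cohen, Haeupler and Schulman [CHS] gave explicit codes of constant distance over alphabets of polylogarithmic size. Explicit codes with all three parameters constant were found recently by Dittmer and Ostrovsky [DO] and, independently, by Wang [Wan].

These codes are far from the optimal trade-off. The code of [DO] has small constant rate and distance and is given without a decoder. Wang's code has rate $1/528$ and a near-linear-time decoder for suffix distance $1/6144$. Tree codes near the Singleton bound were known from random constructions or over growing alphabets [Pud1, Pud2]. List-decodable tree codes were shown to exist by Braverman and Efremenko [BE], without an explicit construction or an efficient decoder.

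For interactive coding, the new codes can be combined with [Sch] or [BKS] to give efficient deterministic schemes at a small constant rate and a small constant error fraction. The two extreme regimes remained open.

* **Maximum noise.** Braverman and Rao [BR] tolerate an error fraction $1/4-\varepsilon$ in exponential time, and show that $1/4$ is the limit for a fixed order of speaking. Ghaffari and Haeupler [GH] reach $1/4-\varepsilon$ efficiently with a randomized scheme or a non-uniform deterministic one. They ask whether a deterministic scheme can be found efficiently.
* **Rate close to 1.** Against a constant fraction of adversarial errors, this was achieved using randomness [Hae] or non-explicit tree codes [CS]. The efficient deterministic scheme of [GHKRW] tolerates an adversarial error fraction $\Omega(1/\log n)$.

### 1.2 Results

**Theorem 1.** Let $R,\varepsilon>0$ be rational with $\delta:=1-R-\varepsilon>0$. There is an infinite $\mathbb F_2$-linear $(a,b)$-code $E$ of rate at least $R$ and distance at least $\delta$, where $1/\varepsilon\le a<b\le(2/\varepsilon)^{O(1)}$. Each of the following takes deterministic time $T^{O_\varepsilon(1)}$.

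1. *Encoding.* Compute $E(x)$ from a message $x$ of length $T$.
2. *List decoding.* Given $y$ of length $T$, list all $x$ such that $E(x)$ is within suffix distance $\delta$ of $y$.
3. *Unique decoding.* Given $y$ of length $T$, find a message $\hat x$ of length at most $T$ with the following property. For every $x$ of length $T$, if the longest common prefix of $x$ and $\hat x$ has length $u$, then $y$ and $E(x)$ differ in at least $\delta(T-u)/2$ positions of $(u,T]$.

Item 3 is the usual guarantee of exhaustive nearest-codeword decoding. In particular, it recovers all of $x$ when the suffix distance is below $\delta/2$. Section 7 shows that neither the distance nor the list-decoding radius can exceed $1-R$, and that linear codes need lists of polynomial size.

**Theorem 2.** For every sufficiently small $\varepsilon>0$, every $n$-bit alternating two-party protocol has the following two simulations. Both are uniform, deterministic and polynomial-time, with fixed length and order of speaking.

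* (a) One sends $O(n/\varepsilon)$ symbols of $\varepsilon^{-O(1)}$ bits each and tolerates a fraction $1/4-\varepsilon$ of adversarial symbol errors.
* (b) The other sends $(1+\varepsilon)n+O_\varepsilon(1)$ bits and tolerates a fraction $\varepsilon^{O(1)}$ of adversarial bit errors.

Part (a) answers the question of [GH] in the standard non-adaptive setting. We also obtain explicit *anytime* codes, in the sense of [SM], at every rate below Shannon capacity.

**Corollary 3.** For every discrete memoryless channel and every rate below its capacity, there is an online code of at least that rate with polynomial-time encoding and decoding such that, for all $j\le T$, the estimate of input symbol $j$ at time $T$ is wrong with probability $O(2^{-\Omega(T-j)})$.

Two limitations should be noted. The exponent of our running time depends on $\varepsilon$, whereas Wang's decoder is near-linear. Also, the relation between rate and noise in Theorem 2(b) is polynomially weaker than in [Hae, CS].

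### 1.3 The construction and its sources

**Folded Reed–Solomon tree codes (Section 3).** At time $t$ we send evaluations of $\sum_j z^{w(j,t)}x_jX^j$. Shifted sums appear in [Yan]. Shifts of logarithmic size are the key idea of [DO, Wan], and recovering coefficients in an offset order is due to [Wan]. Our exponent $w$ is new: it counts points of a multiscale grid. It lets the decoder assign message symbols to received symbols according to the error pattern, wasting almost none of the uncorrupted ones.

**Concatenation with almost no loss (Section 4).** We arrange nested inner codes diagonally, so that a packet with agreement $\beta$ delivers nearly a $\beta$ fraction of its outer symbols. This resembles diagonal layering in wireless coding [Fos].

**Multiplexing with almost no loss (Section 5).** As in [CHS, DO, Wan], different codes protect different time scales. Sending them side by side loses a constant factor in rate. We show that any constant number of codes can be added together so that the decoder may use whichever one it needs. The indexing is borrowed from interference alignment [CJ].

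## 2. Preliminaries

Given $R$ and $\varepsilon$, put $N=\lceil22/\varepsilon\rceil$ and $\eta=1/N$. Let $R_0$ be the least multiple of $\eta$ with $R_0\ge R+9\eta$. Then
$$R_0+12\eta\le R+\varepsilon<1.\tag{1}$$

In Sections 2–5 all codes are $\mathbb F_2$-linear, and constants may depend on $N$. Codes have depth $n$ unless stated otherwise. *Efficient* means deterministic time $n^{O(1)}$, uniformly in $n$. Every code we use can be constructed and encoded efficiently.

### 2.1 Dense sets and decodability

A set $A$ is *$(\rho,h)$-dense on $(s,T]$* if
$$|A\cap(u,T]|\ge\rho(T-u)-h\qquad\text{for all }s\le u\le T.$$
It is *$\rho$-dense* if this holds with $h=0$.

**Lemma 4.** If $A$ is $(\rho+\eta,h)$-dense on $(s,T]$, then it is $\rho$-dense on $(s,T']$ for some $T'\in[s,T]$ with $T'\ge T-Nh$.

*Proof.* Let $T'$ maximize $S(t)=|A\cap(s,t]|-\rho(t-s)$ on $[s,T]$. Maximality gives $\rho$-density on $(s,T']$. It also gives $0\ge S(T)-S(T')\ge\eta(T-T')-h$. ∎

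**Definition.** A code $C$ is *$(\rho,\ell,\Lambda,\lambda)$-decodable* if the following hold whenever $0\le s\le T\le n$ and $T-s\le\Lambda$.

* **(U)** If $x_{\le s}=0$ and $\{t:C(x)_t=0\}$ is $\rho$-dense on $(s,T]$, then $x_{\le T-\lambda}=0$.
* **(L)** Given a message prefix of length $s$ and sets $Y_t$ of at most $\ell$ symbols for $t\in(s,T]$, an efficient algorithm outputs a list. The list contains $x_{\le T-\lambda}$ for every continuation $x$ of the prefix for which $\{t:C(x)_t\in Y_t\}$ is $\rho$-dense on $(s,T]$.

We call $\Lambda$ the *window* and $\lambda$ the *lag*. The list may contain additional entries.

The next lemma decodes several inputs in turn, when each becomes visible once the earlier ones are known.

**Lemma 5 (peeling).** Let $C$ be $(\rho,\ell,\Lambda,\lambda)$-decodable, let $D$ be a constant, and let $h\ge0$ be an integer. There is $\lambda'=O(\lambda+h)$ with the following property. Let $x^1,\dots,x^D$ be inputs to $C$, called *streams*. Let $T-s\le\Lambda$, and let $A$ be $(\rho+\eta,h)$-dense on $(s,T]$.

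* (U) Suppose all streams vanish up to time $s$. Suppose also that, for every $r$ and $t\in A\cap(s,T-h]$, if $x^1,\dots,x^{r-1}$ vanish up to time $t+h$ then $C(x^r)_t=0$. Then all streams vanish up to time $T-\lambda'$.
* (L) Suppose all streams are known up to time $s$. Suppose also that an efficient procedure, given $r$, $t\in(s,T-h]$ and $x^1,\dots,x^{r-1}$ up to time $t+h$, returns at most $\ell$ symbols, which include $C(x^r)_t$ if $t\in A$. Then, without knowing $A$, one can efficiently compute a list containing $(x^1,\dots,x^D)_{\le T-\lambda'}$.

*Proof.* Put $\lambda_0=0$, $\lambda_r=\lambda+N(2h+\lambda_{r-1})$ and $\lambda'=\lambda_D$. Suppose the first $r-1$ streams have been handled up to time $T-\lambda_{r-1}$.

Delete from $A$ all times after $T-\lambda_{r-1}-h$. The remaining set is $(\rho+\eta,2h+\lambda_{r-1})$-dense on $(s,T]$. By Lemma 4 it is $\rho$-dense on some $(s,T']$ with $T'-\lambda\ge T-\lambda_r$.

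In case (U), $C(x^r)$ vanishes on this set, so $x^r$ vanishes up to time $T-\lambda_r$. In case (L), take each candidate for the first $r-1$ streams and use the procedure to form sets $Y_t$, leaving them empty at the deleted times. Run the decoder of $C$ for every possible $T'$. Since $D$ is constant, the time and the list size stay polynomial. ∎

### 2.2 Folded Reed–Solomon block codes

Let $\ell$ be a constant, $\sigma=4\ell N^2$ and $q=2^\kappa$. Let $\gamma$ generate $\mathbb F_q^*$, and write
$$\mathrm{ev}_t(f)=\big(f(\gamma^{\sigma t+i})\big)_{0\le i<\sigma}.$$
Let $I$ be an interval of $h\ge1$ integers with $\sigma h<q$. The evaluation points for $t\in I$ are distinct. Hence a nonzero $f$ of degree less than $k$ satisfies
$$|\{t\in I:\mathrm{ev}_t(f)=0\}|<k/\sigma.\tag{2}$$

The following lemma is known [GR, GW, KRSW]. We include the proof because we need it for all block lengths.

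**Lemma 6.** Let $k\ge1$, and let $Y_t$, $t\in I$, be sets of size at most $\ell$. At most $L(\ell):=(\ell N)^{2\ell N}$ polynomials $f$ of degree less than $k$ satisfy $\mathrm{ev}_t(f)\in Y_t$ for at least $k/\sigma+\eta h$ values of $t$. They can be found in time $q^{O(1)}$.

*Proof.* We may assume $k\le\sigma h$. Put $r=2\ell N$. Find polynomials $Q_0,\dots,Q_r$, not all zero, with $\deg Q_0<k+rh$ and $\deg Q_j\le rh$ for $j\ge1$, such that
$$Q_0(\gamma^{\sigma t+i})+\sum_{j=1}^rQ_j(\gamma^{\sigma t+i})\,y_{i+j-1}=0$$
for all $t\in I$, $y\in Y_t$ and $0\le i\le\sigma-r$. They exist because there are at most $\ell\sigma h=r^2h$ linear constraints and more unknowns.

For $f$ as in the statement, $Q_0(X)+\sum_jQ_j(X)f(\gamma^{j-1}X)$ has degree less than $k+rh$. It has at least $k+\eta\sigma h-rh=k+rh$ roots, so it is zero.

The solutions $f$ of this identity form an affine space $V$. If $V$ is nonempty, then $Q_1,\dots,Q_r$ are not all zero. In the homogeneous equation, divide them by their largest common power of $X$. The lowest exponent $e$ of a nonzero homogeneous solution then satisfies the nontrivial equation $\sum_jQ_j(0)(\gamma^e)^{j-1}=0$. Fewer than $r$ exponents $e<k$ do so. Thus $\dim V<r$, and we can enumerate $V$.

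Call a tuple in $I^r$ *separating* if the evaluations at its entries determine an element of $V$. Each listed $f$ has at least $(\eta h)^r$ separating tuples within its agreement set. Indeed, choose the entries in turn. While some nonzero direction in $V$ vanishes at all entries chosen so far, (2) gives at least $\eta h$ choices that reduce the dimension of the space of such directions. A separating tuple serves at most $\ell^r$ polynomials, so the list has size at most $(\ell/\eta)^r$. ∎

After division by a power of $X$, both (2) and Lemma 6 apply to polynomials whose exponents lie in any fixed interval of $k$ integers.

## 3. Folded Reed–Solomon tree codes

**Proposition 7.** Let $\ell$ be a constant and $\sigma=4\ell N^2$. Suppose $2^\kappa>\sigma\Lambda$ and $\kappa=O(\log n)$. There is an $(R_0+4\eta,\ell,\Lambda,0)$-decodable code of rate $R_0N/(N+1)$. Its output symbols have $c\kappa^2$ bits, for an integer constant $c$.

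### 3.1 The code

Put $\mu=R_0\sigma$, $M=6N^3$ and $M_k=M2^k$. The number $\mu$ is an integer with $\eta\sigma\le\mu\le\sigma$. For $k\ge0$ define
$$\theta_k(v)=\mu M_k\big(\lceil v/M_k\rceil-2\big).$$
This function is nondecreasing. It is constant on each interval $(M_k(i-1),M_ki]$, which we call a *$k$-block*. It satisfies
$$\mu M_k<\mu v-\theta_k(v)\le2\mu M_k,\tag{3}$$
and therefore $\theta_{k+1}(v)<\theta_k(v)$. Define
$$P=\bigcup_{0\le k<\kappa}\big\{(u,v)\in(2^k\mathbb Z)^2:u\ge\theta_k(v)\big\},$$
$$w(j,t)=\big|\{(u,v)\in P:u<j,\ v\ge t\}\big|.$$

Suppose $j\le\mu t$. By (3), a point of the $k$-th set that is counted by $w(j,t)$ has $t\le v<t+2M_k$ and $\mu t-2\mu M_k\le u<\mu t$. There are at most $2M\cdot2\mu M$ such points. Hence
$$w(j,t)\le W:=4\mu M^2\kappa.$$

Let $q=2^\kappa$. In this section the input at time $t$ consists of $\mu$ polynomials $x_j\in\mathbb F_q[z]$ of degree less than $NW$, indexed by $j\in(\mu(t-1),\mu t]$. The output at time $t$ is $\mathrm{ev}_t(f_t)$, where
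$$f_t(X)=\sum_{j=1}^{\mu t}z^{w(j,t)}\,x_j(z)\,X^j.$$
It consists of $\sigma$ polynomials in $z$ of degree less than $(N+1)W$. This gives the stated rate and symbol size.

### 3.2 Assigning message symbols to received symbols

Fix $s<T$ with $T-s\le\Lambda$. A *chain* is a sequence of nonempty rectangles $J_i\times I_i$, for $1\le i\le g$, with three properties.

* **(C1)** The intervals $J_1<\dots<J_g$ partition $(\mu s,\mu T]$. The intervals $I_1<\dots<I_g$ are disjoint and lie in $(s,T]$. Every $(j,t)\in J_i\times I_i$ has $j\le\mu t$.
* **(C2)** If $(u',u]\times(v',v]$ is one of the rectangles, no $(u^*,v^*)\in P$ has $u'<u^*<u$ and $v'<v^*<v$.
* **(C3)** For every rectangle except possibly the first, the lower corner $(u',v')$ is in $P$.

The chain *fits* a set $A$ if $|A\cap I_i|\ge|J_i|/\sigma+\eta|I_i|$ for every $i$.

**Lemma 8.** One can efficiently list $2^{O(\kappa)}$ chains, each with $O(\kappa)$ rectangles, such that every set $A$ that is $(R_0+4\eta)$-dense on $(s,T]$ is fitted by one of them.

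*Proof.* Given $A$, we walk backwards from $(u,v)=(\mu T,T)$. While $u>\mu s$, take the following step.

Let the *scale* $k\ge0$ be least such that $\theta_k(v)<u$. Let $v'$ be the largest multiple of $2^k$ less than $v$, and put $I=(v',v]$. Put
$$\xi=\max\big\{\theta_k(v),\ u-\sigma|A\cap I|+\eta\sigma|I|\big\},\qquad u'=\min\big\{u,\ 2^k\lceil\xi/2^k\rceil\big\}.$$
Move to $(u',v')$. We always have $u'\ge\theta_k(v)$ and $0\le u-u'\le\sigma|I|$. Call the step *capped* if $u'=\theta_k(v)$.

*Progress of one step.* The first step has scale 0. After a step of scale $k$ we have $u'\ge\theta_k(v')>\theta_{k+1}(v')$, so the next scale is at most $k+1$. Since $v'$ is a multiple of $2^k$, it follows that every step of any scale $k$ has $|I|\ge2^{k-1}$.

As $\theta_k(v)$ is a multiple of $2^k$, in an uncapped step $\xi$ equals the second term of the maximum. Using $2^k\le2|I|\le\eta\sigma|I|$, we get
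$$u-u'\ge\sigma|A\cap I|-2\eta\sigma|I|.\tag{4}$$
A capped step satisfies (4) up to an additive loss of $\sigma2^k$.

*An invariant.* We claim that every visited point satisfies
$$\mu v-u\ge\eta\sigma(T-v).\tag{5}$$
This holds at the start. Assume it holds so far, and consider a step of scale $k$ from $(u,v)$ to $(u',v')$.

If $k=0$, then (5) gives $u\le\mu v=\mu(v'+1)$. If $k\ge1$, then $u\le\theta_{k-1}(v)<\mu(v-M_{k-1})\le\mu v'$. In both cases
$$\mu s<u\le\mu(v'+1),\tag{6}$$
so $v'\ge s$.

By (3) and (5), every step so far, including the current one, has the following property: if its scale is $i$, it started at a time in $(T-2NM_i,T]$. This interval meets at most $3N$ of the $i$-blocks. At most one capped step of scale $i$ starts in each $i$-block, because after such a step the first coordinate is at most the value of $\theta_i$ on that block. So there have been at most $3N$ capped steps of each scale.

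If there have been capped steps, let $i^*$ be their largest scale. Their total loss is at most $6N\sigma2^{i^*}$. A capped step of scale $i^*$ ends with first coordinate below $\mu T-\mu M_{i^*}$. Hence
$$\mu M2^{i^*}\le\mu T-u'\le\sigma(T-v').$$
The total loss is therefore at most $6N^2\sigma(T-v')/M=\eta\sigma(T-v')$.

Sum (4) over all steps so far and use the density of $A$:
$$\mu T-u'\ge\sigma(R_0+4\eta)(T-v')-3\eta\sigma(T-v')=(\mu+\eta\sigma)(T-v').$$
This is (5) at $(u',v')$.

*The number of steps.* A step of scale $k\ge1$ has $\mu M_{k-1}<\mu v-u<\mu\Lambda$, so $k<\kappa$. Steps of scale $k$ start in $(T-2NM_k,T]$ and decrease $v$ by at least $2^{k-1}$. Thus the walk has at most $4NM\kappa$ steps.

*The chain.* Each step with $u'<u$ contributes the rectangle $(\max\{u',\mu s\},u]\times I$. List these rectangles in increasing order of time. They fit $A$ because $u'\ge\xi$. Property (C1) follows from (6). Property (C3) holds because $u'$ and $v'$ are multiples of $2^k$ and $u'\ge\theta_k(v')$.

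For (C2), let $(u^*,v^*)\in P$ with $v'<v^*<v$. Then $2^k\nmid v^*$, so the point comes from a set of index $i<k$ in the definition of $P$. Since $M$ is even, $I$ lies in a single $(k-1)$-block. Therefore
$$u^*\ge\theta_i(v^*)\ge\theta_{k-1}(v^*)=\theta_{k-1}(v)\ge u.$$

Finally, $(u,v)$ determines $k$ and $v'$, and leaves at most $\sigma+1$ possible values of $u'$. Enumerate all walks of at most $4NM\kappa$ steps and keep those that give chains. ∎

### 3.3 Making the system triangular

**Lemma 9.** For every chain one can efficiently find integer functions $\varphi,\psi$, bounded by $n^{O(1)}$, such that $\tilde w(j,t)=w(j,t)-\varphi(j)-\psi(t)$ has the following property. For $j\in J_{i'}$ and $t\in I_i$, the value $\tilde w(j,t)$ is nonnegative, is zero if $i'=i$, and is positive if $i'>i$.

*Proof.* Only the $n^{O(1)}$ points $(u,v)\in P$ with $u<\mu T$ and $v>s$ matter. Such a point contributes $\alpha\beta$ to $w(j,t)$, where $\alpha=\mathbf 1[j>u]$ and $\beta=\mathbf 1[t\le v]$. The function $(1-\alpha)(1-\beta)$ differs from $\alpha\beta$ by a function of $j$ plus a function of $t$.

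At least one of these two products vanishes on all the rectangles. Otherwise there are points $(j,t)$ and $(j',t')$ in rectangles with $j'\le u<j$ and $t\le v<t'$. The rectangles increase in both coordinates, so the two points lie in the same rectangle. This contradicts (C2).

For each point of $P$, keep $\alpha\beta$ if it vanishes on all rectangles, and otherwise replace it by $(1-\alpha)(1-\beta)$. The resulting sum $\tilde w$ has the required form, is nonnegative, and vanishes on the rectangles.

If $i'>i$, the lower corner of rectangle $i'$ lies in $P$ by (C3). Its product $\alpha\beta$ vanishes on all rectangles, so it was kept, and it equals 1 on $J_{i'}\times I_i$. ∎

### 3.4 Proof of Proposition 7

Fix a chain. For $j>\mu s$, let $x_j[e]$ be the coefficient of $z^e$ in $z^{\varphi(j)}x_j$, and put
$$F_{e,i}(X)=\sum_{j\in J_i}x_j[e]X^j.$$
These polynomials determine the unknown part of the message. They vanish outside a known range of $n^{O(1)}$ values of $e$. Order the pairs $(e,i)$ lexicographically.

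Take the output symbol at a time $t\in I_i$. Subtract the contribution of the known prefix and multiply by $z^{-\psi(t)}$. The coefficient of $z^e$ in the result is
$$\mathrm{ev}_t(F_{e,i})+\sum_{j\in(\mu s,\mu t]\setminus J_i}x_j[e-\tilde w(j,t)]\,\mathrm{ev}_t(X^j).\tag{7}$$
By Lemma 9, the sum involves only coefficients of polynomials that precede $F_{e,i}$.

**Property (U).** Use a chain that fits the zero set of the codeword. If there were a first nonzero $F_{e,i}$, then (7) would give $\mathrm{ev}_t(F_{e,i})=0$ for at least $|J_i|/\sigma$ times $t\in I_i$. This contradicts (2).

**Property (L).** For each chain from Lemma 8, process the pairs $(e,i)$ in order, as follows.

1. Use (7) and the polynomials already chosen to turn each symbol of $Y_t$, for $t\in I_i$, into a proposed value of $\mathrm{ev}_t(F_{e,i})$.
2. Use Lemma 6 to find all candidates for $F_{e,i}$ that match a proposed value at $|J_i|/\sigma+\eta|I_i|$ or more times. Branch on these candidates.
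3. In each branch, delete from the sets $Y_t$, $t\in I_i$, every symbol whose proposed value disagrees with the chosen candidate.

Output the valid messages found at the ends of the branches. If the chain fits the agreement set of a message $x$, then $x$ is found: on its branch, no symbol of its encoding is ever deleted.

To bound the branching we adapt the erasure argument of [GGR] for interleaved codes. Suppose step 2 returns distinct candidates $F$ and $F'$. By (2), they have equal evaluations at fewer than $|J_i|/\sigma$ times. So the branch of $F$ deletes at least $\eta|I_i|$ symbols that supported $F'$.

The sets $Y_t$, $t\in I_i$, initially hold at most $\ell|I_i|$ symbols. Along any path of the search, rectangle $i$ therefore causes at most $\ell N$ branchings with two or more candidates. The search has at most $L(\ell)^{\ell Ng}=2^{O(\kappa)}$ leaves, so it is efficient. ∎

## 4. Reducing the alphabet

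Let $G:(\mathbb F_2^k)^N\to(\mathbb F_2^b)^B$ be linear, with $kN=bB$. Write $G(c_1,\dots,c_N)=\sum_iG_i(c_i)$. A message has *level $i$* if $c_{i+1}=\dots=c_N=0$. Call $G$ *$(\ell,L)$-nested* if the following hold for every $1\le i\le N$.

* The encoding of a nonzero level-$i$ message has fewer than $(i+1)\eta B$ zero symbols.
* Given a set of at most $\ell$ symbols at each position, at most $L$ level-$i$ messages agree with these sets in $(i+1)\eta B$ or more positions. They can be found efficiently.

Put $\nu=N^2/(N^2+N-1)$, so that $\nu\ge1-\eta$.

**Lemma 10 (concatenation).** Let $C$ be a $(\rho,L,\Lambda,\lambda)$-decodable code of rate $R'$ with $k$-bit output symbols, where $\rho+3\eta\le1$. Let $G$ be $(\ell,L)$-nested as above, with $B\ge N$ and $R'b$ an integer. Then there is a $(\rho+3\eta,\ell,\Lambda,O(B(\lambda+1)))$-decodable code of rate $\nu R'$ with output symbols of $(N^2+N-1)b$ bits.

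*Proof.* **Construction.** Split the input into $N^2$ streams $x^r$, each receiving $R'b$ bits per step. Streams with an index outside $[1,N^2]$ are zero.

Call $((p-1)B,pB]$ *packet $p$*. During packet $p$, each stream receives $R'bB=NR'k$ bits. Regard them as its inputs to $C$ at the $N$ *outer times* $((p-1)N,pN]$, which we call *group $p$*.

The output consists of $N^2+N-1$ *bands*, each sending $b$ bits per step. During packet 1 they send zeros. During packet $p+1$, band $e$ sends
$$\sum_{i=1}^NG_i\big(C(x^{e-i+1})_{(p-1)N+i}\big).$$
This code is online and linear, with the stated rate.

**One outer symbol.** Let $t=(p-1)N+i$ with $1\le i\le N$, and consider band $r+i-1$ during packet $p+1$. Its $i$-th term encodes $C(x^r)_t$. Its later terms involve only streams before $r$, at outer times at most $t+N$. Subtracting these terms leaves the encoding of a level-$i$ message.

Let $A$ be the zero set in case (U), or the agreement set in case (L). Put $t$ in a set $A'$ if packet $p+1$ contains at least $(i+1)\eta B$ elements of $A$. For $t\in A'$, nestedness gives the following.

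* In case (U), if the earlier streams vanish up to outer time $t+N$, then $C(x^r)_t=0$.
* In case (L), from the earlier streams up to outer time $t+N$ we can compute at most $L$ symbols that include $C(x^r)_t$.

**Density of $A'$.** Suppose $A$ is $(\rho+3\eta)$-dense on $(s,T]$. We may assume $T\ge s+2B$, since otherwise the lag makes the claim trivial. Put
$$s'=N\lfloor s/B\rfloor,\qquad T'=N(\lfloor T/B\rfloor-1).$$
The input up to time $s$ determines the streams up to outer time $s'$. Also $0\le T'-s'\le N(T-s)/B\le\Lambda$.

If a packet contains $\beta B$ elements of $A$, the group that it carries contains at least $\beta N-2$ elements of $A'$. Let $s'\le u\le T'$ and $g=\lfloor(T'-u)/N\rfloor$. The last $g$ groups of $(u,T']$ are carried by the last $g$ complete packets of $(s,T]$. These packets contain at least $(\rho+3\eta)gB-B$ elements of $A$. Hence
$$|A'\cap(u,T']|\ge(\rho+3\eta)gN-N-2g\ge(\rho+\eta)(T'-u)-2N.$$

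Apply Lemma 5 on $(s',T']$ with $h=2N$. It gives (U) and (L) up to outer time $T'-O(\lambda+1)$, and hence up to time $T-O(B(\lambda+1))$. ∎

We use two families of nested codes. The first comes from Lemma 6. Let $\sigma=4\ell N^2$, and suppose $\sigma B<2^\kappa$ and $N\mid\sigma B$. Split the coefficients of a polynomial $f$ of degree less than $\sigma B$ into $N$ equal consecutive parts, lowest degrees first. Encode $f$ by $(\mathrm{ev}_t(f))_{1\le t\le B}$. A level-$i$ message has degree less than $i\eta\sigma B$. By (2) and Lemma 6, this code is $(\ell,L(\ell))$-nested, with $b=\sigma\kappa$.

The second family has a constant alphabet.

**Lemma 11.** Let $b\ge2N$ be a constant. Suppose $N\le B=O(\log n)$ and $N\mid bB$. Then a $(1,2^{4N})$-nested code with these parameters can be constructed efficiently.

*Proof.* Identify the domain and range with $\mathbb F_{2^{bB}}$. Let $G(\xi)=\sum_{j=0}^{4N-1}g_j\xi^{2^j}$, with independent uniform coefficients $g_j$. Moore matrices of linearly independent elements are invertible. So the values of $G$ on up to $4N$ linearly independent inputs are independent and uniform.

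Fix a level $i$. There are $2^{i\eta bB}$ messages of that level. A uniform word agrees with a fixed word in $(i+1)\eta B$ or more positions with probability at most $2^B2^{-(i+1)\eta bB}$. So the first requirement fails with probability at most $2^{(1-\eta b)B}\le2^{-B}$.

If the second requirement fails, some word has this much agreement with $4N$ linearly independent messages. The probability of that event is at most
$$2^{bB}\cdot2^{4N(1-\eta b)B}\le2^{-bB}.$$
The total failure probability is at most $2N2^{-B}<1$. Finding $G$ and decoding it by exhaustive search take time $2^{O(B)}$. ∎

**Proposition 12.** There are integers $a_0,b_0$ with $3N\le b_0\le N^{O(1)}$ and $R_0(1-\eta)^3\le a_0/b_0\le R_0$ such that, for all $2\le\Lambda\le n$, there is an $(R_0+10\eta,1,\Lambda,O(\log^2\Lambda))$-decodable $(a_0,b_0)$-code. The exponent in the bound on $b_0$ is absolute.

*Proof.* Put $\ell_1=2^{4N}$ and $\sigma_1=4\ell_1N^2$. Let $\kappa$ be the least multiple of $(N+1)\sigma_1$ that exceeds $\log_2\Lambda$ by a sufficiently large constant. Start with Proposition 7 for $\ell=L(\ell_1)$. Its symbols have $c\kappa^2$ bits.

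Apply Lemma 10 with the nested folded Reed–Solomon code for $\ell_1$. This code has $b=\sigma_1\kappa$ and $B=Nc\kappa/\sigma_1$. The choice of $\kappa$ ensures the divisibility conditions and $\sigma_1B<2^\kappa$. The result is $(R_0+7\eta,\ell_1,\Lambda,O(\kappa))$-decodable. Its rate is $R'=\nu R_0N/(N+1)$, and its symbols have $(N^2+N-1)\sigma_1\kappa$ bits.

Apply Lemma 10 again, using Lemma 11 with
$$b=(N+1)(N^2+N-1),\qquad B=N\sigma_1\kappa/(N+1).$$
Here $R'b=R_0N^3$ is an integer. The resulting code has lag $O(\kappa^2)$ and rate $\nu^2R_0N/(N+1)$. Its symbol size is $b_0=(N+1)(N^2+N-1)^2$. ∎

For the most recent symbols we use a short convolutional code, as in [Sch].

**Lemma 13.** There is an $(R_0+\eta,1,\lceil\log_2n\rceil,0)$-decodable $(a_0,b_0)$-code.

*Proof.* Put $\Lambda=\lceil\log_2n\rceil$ and $C(x)_t=\sum_{i=0}^{\Lambda-1}H_ix_{t-i}$, where the $H_i$ are uniform $b_0\times a_0$ binary matrices and $x_t=0$ for $t\le0$.

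If $x_1\ne0$, the first $h\le\Lambda$ output symbols are independent and uniform. The probability that some such $x$ has at least $(R_0+\eta)h$ zeros among them is at most
$$2^{a_0h}\,2^h\,2^{-(R_0+\eta)b_0h}\le4^{-h}.$$
These bounds sum to less than 1. So exhaustive search finds, in time $2^{O(\Lambda)}$, matrices for which this never happens.

Property (U) follows by shifting the first nonzero input to time 1. For (L), list all $2^{O(\Lambda)}$ continuations. ∎

## 5. Multiplexing and the proof of Theorem 1

Let $C_1,\dots,C_m$ be $(a_0,b_0)$-codes, with $m$ constant. We define a code $\mathrm{Mux}(C_1,\dots,C_m)$. Its input consists of streams $x^r$ indexed by $r\in\{1,\dots,N\}^m$, and all other streams are zero. Its output consists of bands indexed by $e\in\{1,\dots,N+1\}^m$. At time $t$, band $e$ sends
$$\sum_{i=1}^mC_i(x^{e-\mathbf 1_i})_t,$$
where $\mathbf 1_i$ is the $i$-th unit vector. The rate is at least $(1-\eta)^ma_0/b_0$.

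**Lemma 14 (multiplexing).** If any one $C_i$ is $(\rho,\ell,\Lambda,\lambda)$-decodable, then $\mathrm{Mux}(C_1,\dots,C_m)$ is $(\rho+\eta,\ell,\Lambda,O(\lambda))$-decodable. In particular, lag zero is preserved.

*Proof.* Order the streams by decreasing $i$-th coordinate, breaking ties arbitrarily. Band $r+\mathbf 1_i$ is the sum of $C_i(x^r)$ and encodings of the streams $r+\mathbf 1_i-\mathbf 1_{i'}$ for $i'\ne i$. Those streams have a larger $i$-th coordinate than $r$, so they precede it. Once they are known up to time $t$, their contribution at time $t$ can be subtracted. If they vanish up to time $t$, so does their contribution. Apply Lemma 5 with $h=0$. ∎

**Covering all scales.** For large $n$, let $\mathcal T_n$ be the following triple of depth-$n$ codes:

* the code of Proposition 12 with window $\Lambda_1=n$;
* the code of Proposition 12 with window $\Lambda_2=\lceil\log_2^3n\rceil$;
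* the code of Lemma 13, with window $\Lambda_3=\lceil\log_2n\rceil$.

Put $\rho=R_0+11\eta$. Consider any multiplex of six codes that includes these three. By Lemma 14 it is $(\rho,1,\Lambda_j,\lambda_j)$-decodable for each $j=1,2,3$, where
$$\lambda_1=O(\log^2n),\qquad\lambda_2=O((\log\log n)^2),\qquad\lambda_3=0.$$
For $n$ at least some constant $n_0$, we have $\lambda_1\le\Lambda_2$ and $\lambda_2\le\Lambda_3$.

A set that is $\rho$-dense on $(s,T]$ is $\rho$-dense on every suffix of that interval. So we can apply the three guarantees in turn, reaching times $T-\lambda_1$, then $T-\lambda_2$, then $T$. For (L) we continue from every entry of the previous list. Hence the multiplex is $(\rho,1,n,0)$-decodable.

**Infinite depth.** We overlap horizons as in [DO], but multiplex them. Put $n_i=n_0N^i$ for $i\ge0$, and $n_{-1}=n_{-2}=0$. Define six infinite codes as follows.

* For even $i$, at times in $(n_{i-2},n_i]$, the codes $C_1,C_2,C_3$ send what the triple $\mathcal T_{n_i}$ would send on the same input.
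* For odd $i$, the codes $C_4,C_5,C_6$ do the same.

Let $E=\mathrm{Mux}(C_1,\dots,C_6)$. Its rate is at least $R_0(1-\eta)^9\ge R$. Its symbol sizes are $a=N^6a_0$ and $b=(N+1)^6b_0$, which satisfy the stated bounds. Encoding up to time $T$ uses only codes of depth $O(T)$. This proves item 1.

**List decoding.** Let $T\in(n_{i-1},n_i]$. On $(n_{i-2},T]$, the code $E$ agrees with a depth-$n_i$ multiplex $E'$ that includes $\mathcal T_{n_i}$. Also $n_{i-2}\le\eta T$.

Suppose $A$ is $(1-\delta)$-dense on $(0,T]$. By (1), $\rho+\eta\le1-\delta$. So $A\cap(n_{i-2},T]$ has at least $(\rho+\eta)(1-\eta)T\ge\rho T$ elements, and it follows that this set is $\rho$-dense on $(0,T]$.

Applying the decodability of $E'$ shows that $E$ satisfies (U) and (L) on $(0,T]$, with density $1-\delta$ and lag zero. For item 2, run (L) and keep the messages whose encodings are within suffix distance $\delta$ of $y$.

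**Distance.** We argue as in [Wan, Lemma 2.1]. By linearity it suffices to consider a message $x$ whose first nonzero symbol is $x_{u+1}$. Let $Z$ be the zero set of $E(x)$, and suppose that $|Z\cap(u,T]|>(1-\delta)(T-u)$.

The function $|Z\cap(0,t]|-(1-\delta)t$ increases on $[0,u]$ and is larger at $T$ than at $u$. So it attains its maximum over $[0,T]$ at some $T'>u$. Then $Z$ is $(1-\delta)$-dense on $(0,T']$, and (U) gives $x_{u+1}=0$. This is a contradiction.

**Unique decoding.** We minimize a Fano-type metric. For a message $x'$ of length $T'\le T$, put
$$\Phi(x')=d\big(E(x'),y_{\le T'}\big)+\delta(T-T'),$$
where $d$ is Hamming distance. Comparing a minimizer with its own prefixes shows that its encoding is within suffix distance $\delta$ of the corresponding prefix of $y$. So we can find a minimizer $\hat x$, possibly the empty message, by list decoding every prefix of $y$.

Let $x$ and $u$ be as in item 3, and let $T'$ be the length of $\hat x$. Let $d_0$ and $d_1$ count the disagreements of $E(x)$ with $y$ on $(0,u]$ and on $(u,T]$. The distance of $E$ and the triangle inequality give
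$$d_0+d_1=\Phi(x)\ge\Phi(\hat x)\ge d_0+\big(\delta(T'-u)-d_1\big)+\delta(T-T').$$
Thus $d_1\ge\delta(T-u)/2$. This completes the proof of Theorem 1. ∎

## 6. Applications

Let $\pi$ be an $n$-bit alternating protocol, extended indefinitely by zeros. Each party has oracle access to its own next-bit function.

Both simulations run for $H$ rounds. In each round, each party adds one symbol to its message stream and conveys the next symbol of the encoding under $E$. After each round, both run the decoder of Theorem 1(3).

Let $m(i)\le i$ be the largest $m$ such that, after round $i$, both parties have correctly decoded the other's first $m$ symbols. Let $e(i)$ count the code symbols received incorrectly in the first $i$ rounds, and put $S(i)=i-2e(i)/\delta$. Then
$$S(0)=0,\qquad S(i+1)\le S(i)+1,\qquad S(i)\le S(m(i)).\tag{8}$$
The last inequality is Theorem 1(3).

### 6.1 Proof of Theorem 2(a)

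We use a version of the Braverman–Rao protocol [BR]. Take $R=\varepsilon$ in Theorem 1, so that $\delta=1-2\varepsilon$. Put $c=\lceil2/\varepsilon\rceil$ and $H=\lfloor2n/\varepsilon\rfloor+1$.

**Announcements.** A *node* is a partial transcript. Its *owner* is the party who sends its last bit. To *announce* a node, its owner sends two things:

* the last two bits of the node, or its only bit;
* the difference $\Delta\ge1$ between the round in which this announcement starts and the round in which she completed the announcement of the node's grandparent. For nodes of length at most 2, the latter round is taken to be 0.

The number $\Delta$ is sent as a sum of $\lceil\Delta/c\rceil$ integers from $\{1,\dots,c\}$, one per round, with start and end flags. Including an idle symbol, this needs $O(1/\varepsilon)$ message symbols. They fit in $a\ge1/\varepsilon$ bits when $\varepsilon$ is small. A prefix of a message stream determines the announcements completed within it. Malformed and incomplete announcements are ignored.

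**The protocol.** Before each round, a party walks down from the root of the protocol tree.

* On her own turn, she considers the child prescribed by $\pi$. If she has already announced it, she moves there. Otherwise she stops, and that child is her *target*.
* On the other party's turn, she moves to the child announced first in her current decoded string. If there is none, she stops without a target.

If an announcement of her target is in progress, she continues it. Otherwise she abandons any announcement in progress and starts one for the target, or idles if she has no target. At the end, each party walks once more and outputs the first $n$ bits of the walk.

**Analysis.** Let $p_k$ be the true transcript of length $k$. Let $\tau_k$ be the round in which its announcement is completed, or $H$ if this never happens. Put $\tau_0=\tau_{-1}=0$ and $t_k=\max_{j\le k}\tau_j$. Note that $\tau_k\ge\tau_{k-2}$.

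The last bit of every genuine announcement obeys $\pi$. Therefore, if $t_k<H$ and $m(i)\ge t_k$, both walks after round $i$ pass through $p_k$.

Put $F_k=\max_{0\le i\le t_k}S(i)$ and $o_k=\lceil(\tau_k-\tau_{k-2})/c\rceil$. We claim that
$$F_k\le F_{k-1}+o_k+1.$$
Let $i\in(t_{k-1},t_k]$, so that $i\le\tau_k$. Let $j$ be the largest index in $[t_{k-1},i)$ such that $j=t_{k-1}$ or $m(j)<t_{k-1}$. By (8), $S(j)\le F_{k-1}$.

In each of the rounds $j+2,\dots,i$, the owner of $p_k$ has target $p_k$. So these rounds belong to a single announcement, which lasts at most $o_k$ rounds. Thus $i-j\le o_k+1$, and (8) proves the claim.

Summing over $k$ gives $F_n\le2H/c+2n<2\varepsilon H$. On the other hand, $e(H)\le(1/4-\varepsilon)2H$, so
$$S(m(H))\ge S(H)\ge H-\frac{1-4\varepsilon}{1-2\varepsilon}H\ge2\varepsilon H.$$
Hence $t_n<m(H)\le H$, and both parties output $p_n$. ∎

### 6.2 Proof of Theorem 2(b)

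We combine Schulman's rewinding [Sch] with a systematic code, as in [GHKRW]. Let $\beta$ be a small constant multiple of $\varepsilon$. Take $E$ with rate at least $1-2\beta$, distance $\delta=\beta$ and $a\ge1/\beta$.

We may assume that $E$ is systematic. Indeed, the map $x_t\mapsto E(0,\dots,0,x_t)_t$ is injective, so it is invertible on some $a$ output coordinates. Use these coordinates of $E(x)_t$ as the new message symbol. This change of variables is efficient, online and invertible, and it preserves common prefixes.

Let $k$ be the largest even integer at most $a-2$, and put $H=\lceil(1+\beta)n/k\rceil$. Each party keeps a stack of $k$-bit transcript blocks. In each round she estimates the other stack from her decoded string and chooses an action:

* *push* if the two stacks are equal;
* *wait* if hers is a proper prefix of the other;
* *pop* her top block otherwise.

The parties then exchange $k$ alternating bits without coding. A pushing party continues $\pi$ from her stack and pushes her view of these bits. Any other party sends zeros.

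A party's message symbol consists of her action and her view of the $k$ bits. She transmits only the other $b-k$ bits of her code symbol. The receiver fills in the missing $k$ bits from his own view. A round costs $k+2(b-k)=(1+O(\beta))k$ bits. In a round with no corrupted bit, both code symbols are received correctly.

Suppose $f$ bits are corrupted in total, so that $S(H)\ge H-4f/\beta$. By (8), $S$ reaches a strict new maximum at least $S(H)$ times, and $m(i)=i$ at each such time. So all but $5f/\beta$ rounds are *good*: they are uncorrupted and begin with both decodings fully correct.

Let $p$ be the length, in blocks, of the common prefix of the two stacks. This prefix is part of the true transcript, since each party's own bits in her stack obey $\pi$. Let $\Psi$ be $3p$ minus the sum of the two stack lengths, so that $\Psi\le p$. A good round increases $\Psi$ by at least 1, and any round decreases it by at most 5. At the end,
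$$p\ge H-30f/\beta.$$
At most $2bH$ bits are sent. So $p\ge n/k$ whenever the error fraction is at most a small constant times $\beta^2/b=\varepsilon^{O(1)}$. Both parties output the first $n$ bits of their stacks. ∎

### 6.3 Proof of Corollary 3

Let $r>0$ be below capacity. Choose $R<1$ such that $r/R$ is still below capacity, and take $E$ with $\delta=(1-R)/2$. By Shannon's theorem, for some constant $g$ there is a block code that carries $gb$ bits at rate at least $r/R$, with maximal error probability at most $\delta/4$.

Run $g$ copies of $E$, and send their outputs at each step with this block code. Decode each copy by Theorem 1(3). If input $j$ is wrong or missing at time $T$, then for some $u<j$ at least $\delta(T-u)/2$ of the blocks in $(u,T]$ were decoded incorrectly. The Chernoff bound, summed over $u<j$, gives probability $O(2^{-\Omega(T-j)})$. ∎

## 7. Optimality

**Distance and radius.** Consider any infinite code of rate $R$, linear or not, and let $\rho<R$. By pigeonhole, $2^{\Omega(T)}$ messages of length $T$ have encodings that share their last $\lceil\rho T\rceil$ symbols. Any two of them show that the distance is at most $1-\rho$. All of them lie within suffix distance $1-\rho$ of a single word. So neither the distance nor the radius for polynomial-size lists can exceed $1-R$.

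**List size.** Consider an infinite linear tree code of rate $R$ and positive distance, and let $\tau>(1-R)/2$. We show that some word has $T^{\Omega(1)}$ codewords within suffix distance $\tau$. In particular, the unique-decoding radius in Theorem 1 is also optimal.

Let $Q\ge2/R$ be a large integer and put $h_i=Q^i$. For each $i\ge1$ with $h_i\le T$, counting dimensions gives a nonzero codeword $c_i$ of length $T$ supported in
$$Z_i=(T-h_i,\ T-\lceil Rh_i\rceil+1].$$
The intervals $Z_i$ are disjoint. Let $y$ equal $\sum_ic_i$ at even positions and zero at odd positions. Within each $Z_i$, any subset sum of the $c_i$ differs from $y$ only at positions of one parity.

Take a suffix of length $h$ that meets some $Z_i$, and let $i$ be the largest such index. Then $h\ge Rh_i$. The number of disagreements in the suffix is at most
$$\frac{(1-R)h}2+1+h_{i-1}\le\Big(\frac{1-R}2+\frac2{RQ}\Big)h\le\tau h$$
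for large $Q$. So all $2^{\lfloor\log_QT\rfloor}$ subset sums are within suffix distance $\tau$ of $y$.
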